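\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalheight=24 true cm, totalwidth=15 true cm]{geometry}

\title{A Skolem-Mahler-Lech theorem for $G$-operators\\ outside a set of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[theo]{Example}

\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\s}{\sigma}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Gl}{\operatorname{GL}}
\newcommand{\seq}{\operatorname{Seq}}

\begin{document}
\maketitle

\begin{abstract}
We show that the Skolem-Mahler-Lech theorem holds for the Taylor coefficients of the solutions of any $G$-operator, for example of any algebraic function over $\Qb$, at every base point outside a set of algebraic numbers of bounded height. At such a point a solution is a polynomial or has only finitely many vanishing coefficients.

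The proof rests on a specialization theorem for differential systems compatible with a shift. This theorem also extends the bounded height theorem of Amoroso, Masser and Zannier from power sums of polynomials to holonomic sequences of polynomials.
\end{abstract}

\section{Introduction}

Let $L=a_d(x)\partial^d+\cdots+a_0(x)$ be a linear differential operator with coefficients in $\Qb[x]$, and let $f=\sum f_n(x-\alpha)^n$ be a solution of $L$ at a point $\alpha\in\C$. The sequence $(f_n)$ satisfies a linear difference equation with rational function coefficients, and this equation varies algebraically with $\alpha$. Two problems arise.

\bigskip

\noindent{\bf Problem SML:} Do the indices $n$ with $f_n=0$ form a finite union of arithmetic progressions?

\bigskip

\noindent{\bf Problem BH:} Suppose that polynomials $u_n\in\Qb[t]$ satisfy a linear difference equation in $n$ and a linear differential equation in $t$. Is the height of the roots of $u_n$ bounded independently of $n$?

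\bigskip

Problem SML goes back to Rubel \cite{Rubel}. Wibmer \cite{Wibmer} proved that, in its general form, it is equivalent to the existence of Picard-Vessiot extensions inside the ring of sequences and to a case of the dynamical Mordell-Lang conjecture. See \cite{Xie} for a survey. The answer is known to be affirmative up to a set of indices of density zero \cite{Bezivin,Methfessel}. Bell, Burris and Yeats \cite{BBY} gave a complete answer for monic recurrences with polynomial coefficients and constant non-zero trailing coefficient. Their $p$-adic method needs a prime modulo which the recurrence is never singular. The recurrences attached to algebraic functions, and to Picard-Fuchs equations, typically have no such prime.

For Problem BH, Beukers \cite{Beukers} treated $t^n+(1-t)^n-1$. Amoroso, Masser and Zannier \cite{AMZ} treated general power sums, on arbitrary curves, and Ostafe and Shparlinski \cite{OS} applied their theorem to the zeros of recurrences that depend on a parameter. In these works the coefficients of the recurrence do not depend on $n$.

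Our principal result (Theorem \ref{theo:G}) concerns $G$-operators. This class contains the minimal equations of all algebraic functions over $\Qb$ and of all $G$-functions, and all Picard-Fuchs equations over $\Qb$. \emph{For every $G$-operator there is a constant $C$ such that, if $\alpha$ is transcendental or of height greater than $C$, then every non-polynomial solution at $\alpha$ has only finitely many vanishing coefficients.} So Problem SML has an affirmative answer at all but finitely many points of each number field. There is no restriction on the order, on the initial values or on the number of dominant singularities.

We also solve Problem BH for all holonomic sequences with $h(u_n)=O(n)$: the answer is affirmative apart from boundedly many roots of each $u_n$, and these exceptions do occur (Corollary \ref{cor:BH}). This gives a Skolem-Mahler-Lech theorem in general one-parameter families (Corollary \ref{cor:family}). We do not solve Problem SML in full. Operators which are not $G$-operators, and base points of small height, remain open.

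The method is a version, uniform in $n$, of Bombieri's argument on global relations between values of $G$-functions \cite{Bombieri}. The idea of applying Siegel's lemma and Wronskians to functions of degree about $n$ is due to \cite{AMZ}. We use simultaneous Pad\'e approximants and control their derivatives as D.~and G.~Chudnovsky do \cite{Chudnovsky}, and the last step is Lenstra's gap principle for lacunary polynomials \cite{Lenstra}. The usual zero estimates, which rest on the Fuchs relation \cite{BB}, have an error of order $n$, and this is too large here. The new ingredient is that the difference equation removes this error: an invariant subspace of the differential system either has bounded degree or has degree at least proportional to $n$.

\section{Holonomic systems and preliminaries}

We regard $\Qb$ as a subfield of $\C$ and put $R=\Qb[t]$ and $F=\Qb(z)$. On $F(t)$ we have the shift $\s\colon z\mapsto z+1$ and the derivation ${}'=d/dt$, and they commute. As in \cite{Wibmer}, a single integer counts as an arithmetic progression.

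For a finite family $y=(y_i)$ in a number field $K$ we put $|y|_v=\max_i|y_i|_v$ and
\[h(y)=\sum_v\frac{[K_v:\Q_v]}{[K:\Q]}\log\max(1,|y|_v).\]
The height of a polynomial, or of a vector of polynomials, is the height of the family of all its coefficients. We need two standard facts.

\begin{enumerate}
\item[(H1)] (Gelfond's inequality, \cite[Section 1.6]{BG}.) If $\delta\in R$ and $Z\in R^N$ are non-zero, then some non-zero scalar multiple of $Z$ has height at most $h(\delta Z)+O_N(1+\deg\delta Z)$.
\item[(H2)] (The absolute Siegel lemma, \cite{RT}.) If a non-zero subspace $V\subset\Qb^M$ is defined by linear equations, each of height at most $H$, then $V$ contains a non-zero vector of height at most $M(H+\log M)/\dim V+M$.
\end{enumerate}

Let $\M\subset\Qb(t)^N$ be a subspace of dimension $k$. A \emph{Pl\"ucker vector} of $\M$ is a generator $w$ of the line $\bigwedge^k\M$ whose entries are coprime polynomials. We put $\deg\M=\deg w$. The module $\M\cap R^N$ is a direct summand of $R^N$. It has a basis of vectors of degree at most $\deg\M$, because a subbundle of degree $-D$ of a trivial bundle on $\mathbb{P}^1$ is a sum of line bundles $\mathcal{O}(-d_i)$ with $d_i\geq0$ and $\sum d_i=D$. The values of such a basis at $\alpha\in\Qb$ span a $k$-dimensional space, which we denote by $\M(\alpha)$.

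\begin{defi}
A matrix $B\in F(t)^{N\times N}$ is \emph{admissible} if
\begin{enumerate}
\item[(i)] there exists $A\in\Gl_N(F(t))$ with $A'=\s(B)A-AB$, and
\item[(ii)] there exists a non-zero $p\in R$ such that $pB$ has entries in $F[t]$.
\end{enumerate}
\end{defi}

Condition (i) says that $y\mapsto Ay$ transforms the system $y'=By$ into $y'=\s(B)y$. For large $n\in\N$ we put $B_n=B(n,t)$ and $\nabla=d/dt-B_n$. A subspace of $\Qb(t)^N$ is \emph{horizontal} (for $B_n$) if it is stable under $\nabla$. The operator $\nabla$ acts on exterior powers by the Leibniz rule. The matrices describing these actions again come from admissible matrices.

\begin{lemma}\label{lemma:local}
Let $B$ be admissible and $b\in\mathbb{P}^1(\Qb)$. Put $\tau=t-b$, or $\tau=1/t$ if $b=\infty$. There is a finite set of pairs $(\rho,\varphi)\in\Q\times\Qb[\tau^{-1}]$ with the following property for all large $n$. If $w\in\Qb[[\tau]]^N$ has non-zero constant term and $\nabla w=\omega w$ with $\omega\in\Qb((\tau))$, then for one of these pairs
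\[\omega\,dt=\big(\rho n+\varphi+O(\tau)\big)\,d\tau/\tau.\]
\end{lemma}
\begin{proof}
Put $\theta=\tau\,d/d\tau$. We use the formal classification of differential systems over the algebraic closure $\overline F$ \cite[Chapter 3]{vdPS}. For some $\nu\geq1$ and $s=\tau^{1/\nu}$, a matrix $G\in\Gl_N(\overline F((s)))$ transforms $y'=By$ into
\[\theta y=\Big(\bigoplus_i(\lambda_i+C_i)\Big)y.\]
Here $\lambda_i\in s^{-1}\overline F[s^{-1}]$, and $C_i$ is a matrix over $\overline F$ with a single eigenvalue $e_i$. The set of pairs $(\lambda_i,\ e_i\bmod\frac1\nu\mathbb{Z})$ depends only on the equivalence class of the system.

Extend $\s$ to $\overline F$. By (i), $\s$ permutes these pairs, so some power $\s^k$ with $k\geq1$ fixes all of them. An element of $\overline F$ fixed by $\s^k$ lies in $\Qb$, since its minimal polynomial over $F$ is fixed too. Therefore $\lambda_i$ has coefficients in $\Qb$. Moreover $\s^k(e_i)-e_i=k\rho_i$ with $\rho_i\in\Q$, and so $e_i-\rho_iz\in\Qb$.

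Truncating $G$, we may assume that its entries are Laurent polynomials, at the cost of an error $O(s)$ in the transformed matrix. The coefficients of $G$, of the $C_i$, and of the expansions of $G^{-1}$ and $B$ then lie in a finitely generated $\Qb[z]$-subalgebra of $\overline F$. For all large $n$ the map $z\mapsto n$ extends to a homomorphism from this algebra to $\Qb$. We apply it to all our data.

Write $Gw=s^o\tilde w$, where $\tilde w$ is a power series with $\tilde w(0)\neq0$. The integer $o$ is bounded in terms of the pole orders of $G$ and $G^{-1}$. With $\tilde\omega=\omega\,\theta(t)-o/\nu$ we have
\[\theta\tilde w=\Big(\bigoplus_i(\lambda_i+C_i)+\tilde\omega+O(s)\Big)\tilde w.\]
The left hand side is $O(s)$. Choose a block $i$ with $\tilde w_i(0)\neq0$. Then
$(\lambda_i+\tilde\omega)\tilde w_i=-C_i\tilde w_i+O(s)$.
So $\lambda_i+\tilde\omega$ has no pole, and its constant term is $-e_i(n)$. The claim follows.
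\end{proof}

\begin{prop}\label{prop:gap}
Let $B$ be admissible. There are $c\in\N$ and $\varepsilon>0$ such that the following holds for all large $n$.
\begin{enumerate}
\item[(i)] Every horizontal subspace has degree at most $c$ or greater than $\varepsilon n$.
\item[(ii)] A Pl\"ucker vector $w$ of a horizontal subspace satisfies $\nabla w=\omega w$, where $p\omega\in R$. Moreover $\omega=\omega_0+n\omega_1$, with $(\omega_0,\omega_1)$ in a finite subset of $\Qb(t)^2$ independent of $n$.
\item[(iii)] Every polynomial solution of $y'=B_ny$ has degree at most $cn$.
\end{enumerate}
\end{prop}
\begin{proof}
The line spanned by $w$ is horizontal, so $\nabla w=\omega w$ for some $\omega\in\Qb(t)$. The vector $p\omega w$ has polynomial entries and the entries of $w$ are coprime. Hence $p\omega\in R$.

Let $D=\deg w$. We apply Lemma \ref{lemma:local} to the appropriate exterior power of the system. At the zeros of $p$ we apply it to $w$. At infinity we apply it to $t^{-D}w$, for which $\omega$ is replaced by $\omega-D/t$. This describes the polar parts of $\omega$ at all finite points, and also its polynomial part, and proves (ii).

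By the residue theorem,
\[D=\sum_{p(b)=0}\operatorname{res}_b\omega\,dt+\operatorname{res}_\infty(\omega-D/t)\,dt.\]
So $D=\rho n+e$, with $(\rho,e)$ in a finite subset of $\Q\times\Qb$ independent of $n$. The two cases $\rho=0$ and $\rho\neq0$ give (i). For (iii), let $Z$ be a solution of degree $D$, and apply the lemma at infinity to $t^{-D}Z$.
\end{proof}

Let $\seq$ be the ring of $\Qb(t)$-valued sequences, where two sequences are identified if they eventually agree. It is an $F(t)$-algebra, with $z$ acting as the sequence $(n)_{n\in\N}$. The shift $\s$ and the derivation $d/dt$ act on it.

\begin{defi}
A sequence $u=(u_n)$ in $R$ is \emph{holonomic} if the $F(t)$-subspace $\U\subset\seq$ spanned by all shifts of all derivatives of $u$ has finite dimension.
\end{defi}

For example, let $P$ be a Laurent polynomial in several variables with coefficients in $R$. Then the constant terms of $P^n$ form a holonomic sequence \cite{Zeilberger}, of height $O(n)$.

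\begin{lemma}\label{lemma:basis}
Let $u$ be holonomic, with $\U\neq0$ and $h(u_n)=O(n)$. There is a basis of $\U$, written as a column $Z=(Z_n)$, such that $Z'=BZ$ with $B$ admissible. Moreover, for large $n$, the vector $Z_n$ has entries in $R$, and a non-zero scalar multiple of it has height $O(n)$.
\end{lemma}
\begin{proof}
The shift is injective and semilinear on $\U$, hence bijective. For any basis $Z$ we thus have $Z'=BZ$ and $\s(Z)=AZ$ with $A$ invertible. Since the two operators commute, $A'=\s(B)A-AB$.

Call a monic irreducible $\pi\in F[t]$ singular if $\U$ has no $F[t]_{(\pi)}$-lattice stable under $d/dt$. There are finitely many singular $\pi$, and $\s$ permutes them. So they are fixed by a power of $\s$, and therefore lie in $R$. Let $p$ be their product. At each of the finitely many poles of $B$ prime to $p$, replace the lattice spanned by $Z$ with a stable one. This gives a new free $F[t]$-lattice. In a basis of it, $B$ has poles only at the zeros of $p$, so $B$ is admissible.

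There is a non-zero $\delta\in\Qb[z,t]$ such that the entries of $\delta Z$ are $\Qb[z,t]$-linear combinations of shifts of derivatives of $u$. For large $n$, the poles of $Z_n$ therefore have bounded order. They lie among the zeros of $p$, because $Z_n'=B_nZ_n$. After multiplying the basis by a power of $p$, we have $Z_n\in R^N$. Then $\deg Z_n=O(n)$ by Proposition \ref{prop:gap}, and consequently $\deg u_n=O(n)$. So $\delta(n,t)Z_n$ has height $O(n)$, and (H1) applies.
\end{proof}

\section{Bounded height and the specialization theorem}

The following theorem says that a linear relation between the entries of a polynomial solution, at a point of large height, comes from a functional relation of bounded degree.

\begin{theo}\label{theo:main}
Let $B$ be admissible. There is a constant $C$ with the following property. Let $n\geq C$, and let $Z\in R^N$ be a non-zero solution of $y'=B_ny$. Then $Z$ lies in a horizontal subspace $\M$ of degree at most $C$ such that, for every $\alpha\in\Qb$ and every row vector $\ell\in\Qb^N$ with
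\begin{equation}\label{eq:large}
h(\alpha)>C\Big(1+\frac{h(Z)+h(\ell)}{n}\Big),
\end{equation}
the relation $\ell Z(\alpha)=0$ implies that $\ell$ vanishes on $\M(\alpha)$.
\end{theo}
\begin{proof}
Throughout, $n$ is large and implied constants depend only on $B$. A fixed translation of $t$ changes $h(\alpha)$ by $O(1)$, and changes $h(Z)$ by $O(n)$ in view of Proposition \ref{prop:gap}(iii). So we may assume that $p(0)\neq0$. Then $0$ is an ordinary point of the system, and hence $Z(0)\neq0$. Put $\tilde p=tp$ and $H=h(Z)+n$. For $C$ large, (\ref{eq:large}) implies $\tilde p(\alpha)\neq0$.

Let $c,\varepsilon$ be as in Proposition \ref{prop:gap}. Among the horizontal subspaces of degree at most $c$ which contain $Z$, choose $\M$ of minimal dimension $m$. Such subspaces exist, since the whole space has degree zero.

Consider the operators $D_k=\tilde p^{\,k}\nabla^k/k!$. They satisfy
\[(k+1)D_{k+1}=(\tilde p\nabla-k\tilde p')D_k.\]
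So $D_k$ preserves $t^jR^N$ for every $j\geq0$, and raises degrees by at most $c_1k$, for some constant $c_1\geq1$. Since $\nabla Z=0$, we have $D_k(qZ)=q_kZ$ for $q\in R$, where $q_k=\tilde p^{\,k}q^{(k)}/k!$. We fix the parameters
\[\eta=\frac1{8Nc_1},\qquad M=\Big\lfloor\frac{\varepsilon n}{2N}\Big\rfloor,\qquad T=M-\Big\lfloor\frac{(1-\eta)M}{m}\Big\rfloor,\qquad K=\lfloor2\eta M\rfloor.\]
For large $n$ they satisfy
\begin{equation}\label{eq:parameters}
mT\leq(m-1+\eta)M+m,\qquad T+c_1K\leq M':=M-\frac{M}{2N}.
\end{equation}

\medskip

\noindent\emph{Step 1: the approximants.} Let $V$ be the space of those $q\in R$ of degree less than $M$ for which the coefficients of $t^T,\ldots,t^{M-1}$ in $qZ$ vanish. Choose a basis $y_1,\ldots,y_m$ of $\M\cap R^N$ of degree at most $c$, and write $Z=\sum g_iy_i$ with $g_i\in R$. A polynomial $q$ of degree less than $M$ lies in $V$ as soon as the coefficients of $t^{T-c},\ldots,t^{M-1}$ vanish in every $qg_i$. Thus
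\[\dim V\geq M-m(M-T+c)\geq\eta M/2.\]
The equations in the definition of $V$ have height at most $h(Z)$. By (H2) there is a non-zero $q\in V$ with $h(q)=O(H)$.

Let $P\in R^N$ be the vector of degree less than $T$ with $P\equiv qZ\bmod t^M$. It is non-zero, because $Z(0)\neq0$ and $q\not\equiv0\bmod t^M$. Put $P_k=D_kP$. For $k\leq K$ we obtain
\begin{equation}\label{eq:split}
q_kZ=P_k+E_k,\qquad\deg P_k\leq M',\qquad E_k\in t^MR^N.
\end{equation}
As $M'<M$, every non-zero coefficient of $P_k$ or $E_k$ is a coefficient of $q_kZ$. The vector $q_kZ$ has degree $O(n)$ and height $O(H)$.

\medskip

\noindent\emph{Step 2: the approximants span $\M$.} Let $\mathcal P$ be the smallest horizontal subspace containing $P$, and let $m'$ be its dimension. Then $P_0,\ldots,P_{m'-1}$ is a basis of $\mathcal P$. The vector $W=P_0\wedge\cdots\wedge P_{m'-1}$ has degree at most $m'T+O(1)\leq\varepsilon n$. Proposition \ref{prop:gap}(i) now shows that $\deg\mathcal P\leq c$.

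Let $w$ be a Pl\"ucker vector of $\mathcal P$. From $P\wedge w=0$ we get $q\,(Z\wedge w)\equiv0\bmod t^M$. Hence $Z\wedge w$ vanishes at $0$. But $\nabla(Z\wedge w)=\omega\,Z\wedge w$, and $0$ is an ordinary point of this system by Proposition \ref{prop:gap}(ii). So $Z\wedge w=0$, that is, $Z\in\mathcal P$. The minimality of $m$ gives $m'\geq m$.

On the other hand, let $w_\M$ be a Pl\"ucker vector of $\M$. Then $P\wedge w_\M\equiv qZ\wedge w_\M=0\bmod t^M$, while $\deg(P\wedge w_\M)<T+c\leq M$. So $P\in\M$, and therefore $\mathcal P=\M$.

\medskip

\noindent\emph{Step 3: their values span $\M(\alpha)$.} Substitute $P_k=q_kZ-E_k$ into $W$. A non-zero term of the expansion contains $Z$ at most once, so $W$ is divisible by $t^{(m-1)M}$. By (\ref{eq:parameters}), the order $j$ of $W$ at $\alpha$ is at most
\[\deg W-(m-1)M\leq\eta M+O(1).\]
Since $\tilde p(\alpha)\neq0$, the vector $W_0=P\wedge\nabla P\wedge\cdots\wedge\nabla^{m-1}P$ also has order $j$ at $\alpha$. Thus $(\nabla^jW_0)(\alpha)\neq0$. By the Leibniz rule, this is a sum of exterior products of vectors $(\nabla^kP)(\alpha)$ with $k\leq j+m-1\leq K$. Hence $P_0(\alpha),\ldots,P_K(\alpha)$ span $\M(\alpha)$.

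\medskip

\noindent\emph{Step 4: the product formula.} Suppose that $\ell Z(\alpha)=0$ and that $\ell$ does not vanish on $\M(\alpha)$. By Step 3 there is $k\leq K$ with $\xi:=\ell P_k(\alpha)\neq0$. By (\ref{eq:split}) we also have $\xi=-\ell E_k(\alpha)$. Let $v$ be a place of a number field containing all the data. We use the first expression for $\xi$ if $|\alpha|_v\geq1$, and the second otherwise. This gives
\[|\xi|_v\leq\kappa_v\,|\ell|_v\,|q_kZ|_v\cdot
\begin{cases}|\alpha|_v^{M'}&\text{if }|\alpha|_v\geq1,\\ |\alpha|_v^{M}&\text{if }|\alpha|_v<1,\end{cases}\]
where $\kappa_v=1$ at the finite places and $\kappa_v=O(n)$ at the infinite ones. As $h(1/\alpha)=h(\alpha)$, the product formula for $\xi$ yields
\[(M-M')\,h(\alpha)\leq h(\ell)+O(H).\]
But $M-M'\geq\varepsilon n/(5N^2)$. This contradicts (\ref{eq:large}) if $C$ is large enough.
\end{proof}

We can now answer Problem BH.

\begin{cor}\label{cor:BH}
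Let $u$ be a holonomic sequence in $\Qb[t]$ with $h(u_n)=O(n)$. There is a constant $C$ such that every non-zero $u_n$ has at most $C$ distinct roots of height greater than $C$.
\end{cor}
\begin{proof}
We may ignore finitely many $n$, and we may assume that $\U\neq0$. Take $Z$ and $B$ as in Lemma \ref{lemma:basis}. Write $\delta u=gZ$, where $0\neq\delta\in\Qb[z,t]$ and $g$ is a row vector over $\Qb[z,t]$. Suppose that $u_n\neq0$. Let $\M_n$ be the subspace which Theorem \ref{theo:main} attaches to a scalar multiple of $Z_n$ of height $O(n)$. Since $g(n,t)Z_n\neq0$, the row $g(n,t)$ does not vanish on $\M_n$. So there is $y\in\M_n\cap R^N$ of bounded degree with $g(n,t)y\neq0$.

Let $\alpha$ be a root of $u_n$. The row $\ell=g(n,\alpha)$ satisfies $\ell Z_n(\alpha)=0$, and $h(\ell)=O(h(\alpha)+\log n)$. So (\ref{eq:large}) holds once $n$ and $h(\alpha)$ exceed a constant. In this case $\ell$ vanishes on $\M_n(\alpha)$. Hence $\alpha$ is a root of the non-zero polynomial $g(n,t)y$, which has bounded degree.
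\end{proof}

The sequence $t-2^n$ shows that exceptional roots must be allowed. The Hermite polynomials show that the hypothesis on $h(u_n)$ cannot be dropped. The hypothesis of the next corollary holds if the differential module $\U\otimes_{F(t)}\overline F(t)$ is irreducible, or more generally if its composition factors are pairwise non-isomorphic.

\begin{cor}\label{cor:family}
Let $u$ be as in Corollary \ref{cor:BH}, and assume that $\U\otimes_{F(t)}\overline F(t)$ has only finitely many differential submodules. Then for every $\alpha\in\Qb$ outside a set of bounded height, $\{n\in\N\mid u_n(\alpha)=0\}$ is a finite union of arithmetic progressions.
\end{cor}
\begin{proof}
We keep the notation of the preceding proof, and we let $C$ be the constant of Theorem \ref{theo:main}. Let $\Sigma$ be the set of pairs $(z_0,\alpha)$ such that $B(z_0,t)$ is defined and has a horizontal subspace $\M$ of degree at most $C$ with
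\[g(z_0,t)\M\neq0\quad\text{and}\quad g(z_0,\alpha)\M(\alpha)=0.\]
Because the degree is bounded, this is a first order condition over $\Qb$. So $\Sigma$ is constructible. Horizontal subspaces of $\overline F(t)^N$ correspond by duality to differential submodules of $\U\otimes\overline F(t)$, so there are finitely many of them. Each contributes finitely many $\alpha$ to the fibre of $\Sigma$ over the generic point of the $z$-line. Hence $\Sigma$ lies in a curve $\Delta(z,t)=0$.

Only finitely many $\alpha$ make $\Delta(z,\alpha)$ identically zero. For any other $\alpha$ of large height, the preceding proof shows that $\{n\mid u_n(\alpha)=0\}$ and $\{n\mid u_n=0\}$ differ by a finite set.

Let $\U_0\subset\U$ be the differential submodule generated by $u$. The shift permutes the finitely many differential submodules of $\U$, so $\s^k(\U_0)=\U_0$ for some $k\geq1$. Thus $\s^k(u)$ is an $F(t)$-linear combination of $u$ and its derivatives. For large $n$ it follows that $u_n=0$ implies $u_{n+k}=0$. So $\{n\mid u_n=0\}$ is a finite union of arithmetic progressions.
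\end{proof}

\begin{ex}
Corollary \ref{cor:family} applies to power sums $\sum_i c_i(n,t)f_i(t)^n$ with polynomial data and non-constant quotients $f_i/f_j$ for $i\neq j$. This is the situation of \cite{AMZ} and \cite{OS}. It also applies to the Ap\'ery polynomials
\[u_n=\sum_k\binom nk^2\binom{n+k}k^2t^k={}_4F_3(-n,-n,n+1,n+1;1,1,1;t).\]
Indeed, the hypergeometric operator with $z$ in place of $n$ is irreducible, because no upper parameter differs from a lower one, or from $1$, by an integer. With $\theta=t\,d/dt$ we have $(\theta-n-1)^2u_{n+1}=(\theta+n+1)^2u_n$. So the irreducible modules $\U_0$ and $\s(\U_0)$ have a non-zero element in common, and $\U=\U_0$.
\end{ex}

\section{The Skolem-Mahler-Lech theorem for $G$-operators}

Let $L=a_d\partial^d+\cdots+a_0$ have order $d\geq1$ and coefficients in $\Qb[x]$, and put $p=a_d$. There are unique $c_{n,j}\in\Qb(x)$ such that every solution $f$ of $L$ satisfies
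\[\frac{f^{(n)}}{n!}=\sum_{j<d}c_{n,j}f^{(j)}.\]
The $p^nc_{n,j}$ are polynomials of degree $O(n)$.

\begin{defi}
The operator $L$ is a \emph{$G$-operator} if the family of all coefficients of the polynomials $p^kc_{k,j}$, for $k\leq n$ and $j<d$, has height $O(n)$.
\end{defi}

The infinite places always contribute $O(n)$, by Cauchy's estimates. So this is Galochkin's condition on denominators. Picard-Fuchs operators over $\Qb$ are $G$-operators \cite{Andre}, and so is the minimal operator of any $G$-function \cite{Chudnovsky}. We use the following facts from \cite{Andre,DGS}. A $G$-operator has only regular singularities, including the point at infinity, and all its exponents are rational. Products of $G$-operators, and left and right factors of $G$-operators, are $G$-operators.

We first write down the difference equation attached to a $G$-operator $L$. After multiplying $L$ by a polynomial, we have $r:=\deg p\geq d$. Since infinity is a regular singularity,
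\[\tilde L:=\partial^{r-d}L=\sum_{j=0}^r\tilde a_j\partial^j\quad\text{with }\deg\tilde a_j\leq j\text{ and }\tilde a_r=p.\]
The Leibniz rule gives $\partial^n\tilde L=L_n\partial^n$, where
\[L_z=\sum_{j=0}^r\sum_{i=0}^j\binom zi\tilde a_j^{(i)}\partial^{j-i}=:\sum_{j=0}^rb_j(z,x)\partial^j.\]
We have $\partial L_z=L_{z+1}\partial$ and $b_r=p$. The coefficient $b_0=b_0(z)$ does not involve $x$ and has degree $r$ in $z$. Also $\tilde L(x^n)=b_0(n)x^n+\text{lower terms}$. Fix $n_0\in\N$ larger than every integer root of $b_0$. Then polynomial solutions of $L$ have degree less than $n_0$.

If $f$ is a solution of $L$ at $\alpha$, then the sequence $f^{(n)}(\alpha)$ is a solution of
\[E_\alpha=b_r(z,\alpha)\s^r(y)+\cdots+b_0(z)y.\]
Up to sign, the roots of $b_0$ are the exponents of $\tilde L$ at infinity. They are rational, so $E_\alpha$ is singular modulo almost every prime.

\begin{theo}\label{theo:G}
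For every $G$-operator $L$ there is a constant $C$ with the following property. Let $\alpha\in\C$ be transcendental, or algebraic with $h(\alpha)>C$. Then every solution $f=\sum f_n(x-\alpha)^n\in\C[[x-\alpha]]$ of $L$ which is not a polynomial has only finitely many vanishing coefficients.
\end{theo}
\begin{proof}
We take $C$ so large that $p(\alpha)\neq0$. Then $f$ converges near $\alpha$, and
\[f_n=\sum_{j<d}c_{n,j}(\alpha)v_j,\qquad\text{where }v_j=f^{(j)}(\alpha).\]

\medskip

\noindent\emph{Step 1: reduction to algebraic data.} Choose $n_1\geq n_0$ with $f_{n_1}\neq0$. There is a $\Qb$-algebra homomorphism
\[\Qb[\alpha,v_0,\ldots,v_{d-1},p(\alpha)^{-1},f_{n_1}^{-1}]\to\Qb\]
under which the image of $\alpha$ has height greater than $C$. For algebraic $\alpha$ any homomorphism will do. For transcendental $\alpha$, all but finitely many algebraic numbers occur as the image of $\alpha$. The specialized series is a solution of $L$. It is not a polynomial, since its coefficient of index $n_1$ is non-zero, and it keeps all the vanishing coefficients of $f$. So we may assume that $\alpha$ and the $v_j$ are algebraic.

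\medskip

\noindent\emph{Step 2: an admissible system.} Let $\Gamma(z,t)$ and $\Gamma_L(t)$ be the companion matrices of $L_z$ and $L$, written in the variable $t$. The matrix $\Gamma$ is invertible because $b_0\neq0$. The identity $\partial L_z=L_{z+1}\partial$ says that $\Gamma$ transforms $y'=\Gamma y$ into $y'=\s(\Gamma)y$.

Let $X_n$ be the $r\times d$ matrix with entries
\[\frac{(n+i)!}{n!}\,c_{n+i,j}(t),\qquad 0\leq i<r,\quad0\leq j<d.\]
It expresses $f^{(n)}/n!,\ldots,f^{(n+r-1)}/n!$ in terms of $f,\ldots,f^{(d-1)}$, for every solution of $L$. Therefore $X_n'=\Gamma(n,t)X_n-X_n\Gamma_L$. The matrix $Z_n=p^{n+r}X_n$ has polynomial entries, and $h(Z_n)=O(n)$ because $L$ is a $G$-operator. Regarded as a vector of length $N=rd$, it solves $y'=B_ny$, where
\[B\colon Y\mapsto\Gamma Y-Y\Gamma_L+(z+r)\frac{p'}{p}Y.\]
This $B$ is admissible, with $A\colon Y\mapsto p\,\Gamma Y$.

Let $\ell$ be the linear form $Y\mapsto\sum_jY_{0j}v_j$, so that $\ell Z_n(\alpha)=p(\alpha)^{n+r}f_n$. Note that $Z_n\neq0$, since $f$ is not a polynomial. We choose $C$, depending only on $L$, such that (\ref{eq:large}) holds for $Z_n$ whenever $h(\alpha)>C$ and $n\geq h(\ell)$ is large.

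Suppose for a contradiction that $f_n=0$ for infinitely many $n$. From now on $n$ runs through the large such indices. Constants may depend on $\alpha$ and $f$, and $c$ denotes constants independent of $n$. By Theorem \ref{theo:main}, $Z_n$ lies in a horizontal subspace $\M_n$ of bounded degree such that $\ell$ vanishes on $\M_n(\alpha)$.

\medskip

\noindent\emph{Step 3: a functional relation of polynomial size.} Let $w$ be a Pl\"ucker vector of $\M_n$, scaled so that $w(\alpha)$ has Hermitian norm $1$. By Proposition \ref{prop:gap}(ii), $w$ satisfies a differential system whose matrix is holomorphic and $O(n^c)$ on a fixed disc around $\alpha$. So each derivative of $w$ of bounded order is $O(n^c)$ at $\alpha$. Since $w$ has bounded degree, its coefficients are $O(n^c)$.

The map $y\mapsto y\wedge w(\alpha)$ has kernel $\M_n(\alpha)$ and is isometric on the orthogonal complement. So there is a linear form $\tilde\ell$, of norm at most $\|\ell\|$, with $\tilde\ell(y\wedge w(\alpha))=\ell y$ for all $y$. Define $Q_n(t)y=\tilde\ell(y\wedge w(t))$. Then $Q_n$ is a row of complex polynomials of bounded degree with coefficients $O(n^c)$, and
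\[Q_nX_n=0,\qquad Q_n(\alpha)=\ell.\]

For $p(t)\neq0$, let $K_j(x,t)$ be the solution of $L$ in the variable $x$ with $\partial_x^iK_j(t,t)=\delta_{ij}$ for $i<d$. Its $k$-th Taylor coefficient at $x=t$ is $c_{k,j}(t)$. Put
\[H_n(x,t)=\sum_{i<r}\sum_{j<d}\frac{(n+i)!}{n!}\,Q_{n,ij}(t)\,\frac{K_j(x,t)}{(x-t)^i}.\]
The two properties of $Q_n$ now read
\begin{equation}\label{eq:residue}
\operatorname{res}_{x=t}\frac{H_n(x,t)}{(x-t)^{n+1}}\,dx=0\ \text{ whenever }p(t)\neq0,\qquad H_n(x,\alpha)=f(x).
\end{equation}

\medskip

\noindent\emph{Step 4: isolating one singularity.} An entire solution of $L$ has polynomial growth and is therefore a polynomial. So $f$ has a singular point on its circle of convergence. The rest of the proof is complex analysis. After an affine change of $x$ and $t$ we may assume that $\alpha=0$, that the disc of convergence is the unit disc, and that $f$ is singular at $1$.

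Choose $0<\delta<1/4$ such that $1$ is the only zero of $p$ with $|x-1|\leq4\delta$. Put
\[D=\{|x-1|<4\delta\}\smallsetminus[1,\infty),\qquad t_0=1-\delta.\]
Let $\Omega$ be a simply connected domain which contains $0$ and $t_0$, and whose closure lies in the open unit disc and avoids the zeros of $p$. Choose a row $\Phi$ of $d$ independent solutions of $L$ on $\Omega$, with Wronskian matrix $\Psi$. Continue the germ of $\Phi$ at $t_0$ to $D$. The formula $(K_j(x,t))_j=\Phi(x)\Psi(t)^{-1}$ then defines $H_n(x,t)$ for $x\in D$ and $t\in\Omega$ with $x\neq t$. As $f$ is holomorphic on the unit disc, $H_n(x,0)$ is the continuation of $f$ from $t_0$ to $D$.

Let $\gamma_n$ be the Hankel contour which runs from $1+3\delta$ to $1+1/n$ along the lower side of the cut, circles the point $1$ at distance $1/n$, and returns along the upper side. For $t\in\Omega$ put
\[I_n(t)=\int_{\gamma_n}H_n(x,t)\Big(\frac{1-t}{x-t}\Big)^{n+1}dx.\]
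For $x\in\gamma_n$ we have $|x-t|\geq|1-t|-1/n$, because $\operatorname{Re}t<1$. We also have $\Phi(x)=O(n^c)$, because $1$ is a regular singularity. So $I_n$ is holomorphic and uniformly $O(n^c)$ on $\Omega$.

Now let $t$ lie in a small closed disc in $\Omega$ with centre $t_0$ and radius at most $\delta/4$. The contour $\gamma_n$ and the circle $|x-1|=3\delta$ together bound a region in $D$ which contains $t$. By (\ref{eq:residue}), we may replace $\gamma_n$ by this circle, up to sign. On the circle $|1-t|/|x-t|\leq5/7$. Hence $I_n(t)=O(n^c(5/7)^n)$ on the small disc. The two-constants theorem now gives a $\vartheta<1$ such that
\begin{equation}\label{eq:small}
\int_{\gamma_n}\frac{f(x)}{x^{n+1}}\,dx=I_n(0)=O(\vartheta^n).
\end{equation}

On $D$, the function $f$ is a convergent sum of terms $c_{\rho,k}'(1-x)^\rho\log^k(1-x)$. Here $k$ is bounded, and the exponents $\rho$ are rational, bounded below and of bounded denominator. The terms with $\rho\in\N$ and $k=0$ add up to a function holomorphic on $|x-1|<4\delta$, which contributes nothing to (\ref{eq:small}). Some other term is non-zero, since $f$ is singular at $1$. Among these take the smallest $\rho$, and then the largest $k$. By the standard evaluation of Hankel integrals \cite{FO}, the integral in (\ref{eq:small}) is asymptotic to a non-zero constant times
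\[n^{-\rho-1}(\log n)^k\ \text{ if }\rho\notin\N,\qquad n^{-\rho-1}(\log n)^{k-1}\ \text{ if }\rho\in\N.\]
This contradicts (\ref{eq:small}).
\end{proof}

By Northcott's theorem, only finitely many algebraic numbers of any given degree are excluded in Theorem \ref{theo:G}. The theorem also covers all solutions of the difference equation $E_\alpha$, which is the form in which Problem SML is posed in \cite{Wibmer}.

\begin{cor}
Let $L$ be a $G$-operator. For every $\alpha\in\C$ outside a set of algebraic numbers of bounded height, every sequence $y\in\C^\N$ which satisfies $E_\alpha$ for $n\gg0$ is either eventually zero or eventually non-zero.
\end{cor}
\begin{proof}
Since $b_0(n)\neq0$ for $n\geq n_0$, we can change finitely many terms of $y$ so that the recurrence holds for all $n\geq n_0$. From $\partial^nL_{n_0}=L_{n_0+n}\partial^n$ it follows that $\sum_ny(n_0+n)(x-\alpha)^n/n!$ is a solution of $L_{n_0}$. The operator $L_{n_0}$ is a left factor of $\partial^{n_0+r-d}L$, so it is a $G$-operator. Now apply Theorem \ref{theo:G} to $L_{n_0}$.
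\end{proof}

The last example shows that the set of bounded height in Theorem \ref{theo:G} cannot be replaced by a finite set.

\begin{ex}
Let $f=1/(1+x^2)$. Then $f^{(n)}(\alpha)=0$ if and only if
\[\Big(\frac{\alpha-i}{\alpha+i}\Big)^{n+1}=1.\]
So $f$ has infinitely many vanishing Taylor coefficients at $\alpha$ exactly when $\alpha=\cot(\pi j/k)$ for some integers $0<j<k$. These points form an infinite set of bounded height.
\end{ex}

\end{document}
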